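# A Chernoff–Savage theorem for optimal transport ranks in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Optimal transport ranks give distribution-free procedures for multivariate data, but their limit theory has been confined to the null hypothesis and contiguous alternatives. We prove a variance inequality, a linear expansion and a central limit theorem under fixed alternatives, in every dimension. The proof rests on two finite-sample identities: multivariate spacings are exactly Dirichlet distributed, and leave-one-out residuals are negatively correlated. Applications include two-sample rank statistics, rank correlations, the unregularized optimal matching of two samples and, under further hypotheses, the measure of association of Deb, Ghosal and Sen.

## 1. Introduction

Let $X_1,\dots,X_n$, $n\ge2$, be i.i.d. with an absolutely continuous law $\mu$ on $\mathbb R^d$. Fix a *grid* of distinct points $h_1,\dots,h_n$. The *ranks* $(\hat R_1,\dots,\hat R_n)$ are the almost surely unique ordering of the grid that minimizes $\sum_i|X_i-\hat R_i|^2$ [CGHH, DS].

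Deb, Ghosal and Sen [DGS] built a distribution-free measure of association from these ranks. Their first open problem is its limit law under dependence. The difficulty already appears for linear statistics
$$T_n(f)=\sum_{i=1}^n f(X_i,\hat R_i).$$
The ranks are discontinuous in the data. Moreover, Taylor expansion around the population ranks leaves a remainder of order $n^{1-2/d}$ when $d\ge3$, which is not $o(\sqrt n)$ for $d\ge4$.

### 1.1 Previous results

* For $d=1$, the theory under fixed alternatives is due to Chernoff and Savage [CS], Hájek [H], and Ruymgaart, Shorack and van Zwet [RSZ]. Lin and Han [LH] treat Chatterjee's coefficient.
* For $d\ge2$, limit laws of rank statistics are known under the null and contiguous alternatives [DS, HHH, SDHH, DBS, DGS]. Under fixed alternatives there are consistency results and rates [DS, GS].
* For transport between a sample and a *continuous* reference, González-Sanz, Mordant and Sheng [GMS] and Kono [K] prove limit theorems for potentials and for functionals of the map. They require $d\le3$ and smooth domains and densities. Goldman and Huesmann [GH] treat averaged displacements for $d=2,3$.
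* In arbitrary dimension, limit theorems for continuous laws concern the optimal cost [dBL, FM, F], or regularized and smoothed transport [GLN, MBNW].

To my knowledge, no central limit theorem for general $T_n(f)$ was known in any dimension $d\ge2$, nor the bound $\operatorname{Var}T_n(f)=O(n)$.

### 1.2 New results

**Theorem 1 (exact identities).** Let $\mu$ be any absolutely continuous law, and take any grid.

(a) The points $X_1,\dots,X_{n-1}$ determine convex polyhedra $L_1,\dots,L_n$ tiling $\mathbb R^d$ such that, almost surely, $\hat R_n=h_j$ exactly when $X_n\in L_j$. The vector $w=(\mu(L_1),\dots,\mu(L_n))$ is uniformly distributed on the simplex.

(b) For bounded measurable $f$, put $M_i=\mathbb E[f(X_i,\hat R_i)\mid X_l,\ l\ne i]$ and $\Delta_i=f(X_i,\hat R_i)-M_i$. Then
$$\mathbb E\,\Delta_1\Delta_2=-\mathbb E\operatorname{Var}(M_1\mid X_3,\dots,X_n)\le0 .$$

Part (a) extends the classical law of uniform spacings to every dimension. The remaining results use the following assumptions.

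**(A)** $\mu$ is supported on the closure of a bounded convex open set $\Omega$. Its density $p$ is continuous and positive on $\bar\Omega$.

**(B)** The grids lie in the closure of a bounded convex open set $\Lambda$. Their empirical measures $\nu_n$ converge weakly to a law $\nu$ with density bounded above and away from zero on $\Lambda$.

The usual reference, the uniform law on a cube, is allowed.

**Theorem 2 (variance inequality).** Assume (A), and take any grid with $|h_j|\le\rho$. If $f$ is bounded, measurable, and $L$-Lipschitz in its second argument, then
$$\operatorname{Var}T_n(f)\le C(\mu)\,n\,(\|f\|_\infty^2+\rho^2L^2).$$

Let $R=\nabla u$ be the Brenier map from $\mu$ to $\nu$, and let $H=D^2u$. For a bounded vector field $v$, let $\zeta[v]$ be the $\mu$-mean-zero minimizer over $W^{1,1}(\Omega)$ of
$$\int|H^{-1/2}\nabla\zeta-H^{1/2}v|^2\,d\mu .$$
This is the weak solution of $\operatorname{div}\big(p(H^{-1}\nabla\zeta-v)\big)=0$ with zero boundary flux. Section 4 shows that it exists, is unique, and lies in $L^2(\mu)$. Let $\mathcal F$ be the class of functions $f(x,h)$ with $f$ and $\nabla_hf$ continuous on $\bar\Omega\times\bar\Lambda$.

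**Theorem 3 (main theorem).** Assume (A) and (B), with $d\ge1$ arbitrary. Let $Z_i=(X_i,Y_i)$ be i.i.d., with arbitrary marks $Y_i$. Let $f(z,h)$ be bounded, measurable and uniformly Lipschitz in $h$, and suppose $\bar f(x,h)=\mathbb E[f(Z,h)\mid X=x]$ belongs to $\mathcal F$. Put
$$v(x)=\nabla_h\bar f(x,R(x)),\qquad \psi(z)=f(z,R(x))-\zeta[v](x).$$
Then
$$\operatorname{Var}\Big(\sum_i f(Z_i,\hat R_i)-\sum_i\psi(Z_i)\Big)=o(n).$$
In particular, $n^{-1/2}\sum_i\big(f(Z_i,\hat R_i)-\mathbb Ef(Z_i,\hat R_i)\big)\Rightarrow N(0,\operatorname{Var}\psi)$.

The mean cannot in general be replaced by the population value when $d\ge4$. For $\mu=\nu$ and $f=|x-h|^2$, both $\psi$ and the population value vanish, while $\mathbb Ef(X_1,\hat R_1)\ge cn^{-2/d}$ for every grid. Section 5 gives conditions for population centering when $d\le3$.

**Corollary 4 (optimal matching).** Let $\mu$ and $\nu$ both satisfy (A), on $\Omega$ and $\Lambda$. Let $\hat\pi_n$ be the quadratic optimal coupling of independent $n$-samples from them. For $f\in C^1(\bar\Omega\times\bar\Lambda)$ and every $d$,
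$$\sqrt n\Big(\int f\,d\hat\pi_n-\mathbb E\int f\,d\hat\pi_n\Big)\Rightarrow N(0,\operatorname{Var}_\mu\psi+\operatorname{Var}_\nu\psi'),$$
where $\psi'$ is defined like $\psi$, with the two laws exchanged.

For the statistical applications we add a condition on the grids.

**(C)** (B) holds, and the Wasserstein distance $\mathcal W_1(\nu_n,\nu)$ is $O(n^{-c})$ for some $c>0$.

For paired data $(X_i,Y_i)\in\mathbb R^{d_1}\times\mathbb R^{d_2}$, write $\hat U_i,\hat V_i$ for the ranks of the two samples and $U_i=R^X(X_i)$, $V_i=R^Y(Y_i)$ for their population ranks. Write $\zeta^X,\zeta^Y$ for the corresponding operators $\zeta$.

**(D)** The joint law has a positive $C^\infty$ density on its support $\bar\Omega_X\times\bar\Omega_Y$, a product of convex bodies. Both grids satisfy (C).

**Theorem 5 (fixed alternatives).**

(a) Pool independent samples of sizes $n_1=\lambda n+O(\sqrt n)$ and $n-n_1$, where $0<\lambda<1$, from laws $\mu_1,\mu_0$ satisfying (A) on the same $\Omega$. Assume (C). Put $\mu=\lambda\mu_1+(1-\lambda)\mu_0$ and $\pi=\lambda\,d\mu_1/d\mu$. For $J\in C^1(\bar\Lambda)$ and $\zeta=\zeta[\pi\,\nabla J\circ R]$, there are constants $c_n$ such that
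$$n^{-1/2}\Big(\sum_{i\le n_1}J(\hat R_i)-c_n\Big)\Rightarrow N\big(0,\ \lambda\operatorname{Var}_{\mu_1}(J\circ R-\zeta)+(1-\lambda)\operatorname{Var}_{\mu_0}\zeta\big).$$

(b) Assume (D), and let $a,b$ be $C^1$. After centering at their means, $\sum_i a(\hat U_i)b(\hat V_i)$ and
$$\sum_i\big(a(U_i)b(V_i)-\zeta_1(X_i)-\zeta_2(Y_i)\big)$$
differ by $o(\sqrt n)$ in $L^1$. Here $\zeta_1=\zeta^X[\mathbb E(b(V)\mid X=\cdot)\,\nabla a\circ R^X]$, and $\zeta_2$ is defined symmetrically.

Finally, put an undirected simple graph on the $X$-grid and set $W_{ij}=\mathbf 1\{\hat U_i\sim\hat U_j\}/\deg\hat U_i$. For a symmetric kernel $K$, the coefficient of [DGS] is
$$\hat\eta_n=\frac{n^{-1}\sum_{i,j}W_{ij}K(\hat V_i,\hat V_j)-F_n}{n^{-1}\sum_iK(\hat V_i,\hat V_i)-F_n},\qquad F_n=\frac{\sum_{i\ne j}K(\hat V_i,\hat V_j)}{n(n-1)}.$$

**Theorem 6.** Assume (D) and the following.

* $K$ is $C^\infty$, and $D_K=\mathbb EK(V_1,V_1)-\mathbb EK(V_1,V_2)>0$.
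* The density of $X$ satisfies $-D^2\log p_X\succeq cI$ on $\Omega_X$ for some $c>0$.
* The degrees are positive and bounded, all but $o(n)$ of them equal a fixed $k$, and the longest edge tends to zero. Cubic lattice graphs are examples.

Let $V'$ be a conditionally independent copy of $V$ given $X$, and let $\mathsf K=K(V,V')$. Put
$$\begin{aligned}
\mathsf K^\circ&=\mathsf K-\mathbb E[\mathsf K\mid X,V]-\mathbb E[\mathsf K\mid X,V']+\mathbb E[\mathsf K\mid X],\\
\psi&=2\mathbb E[\mathsf K\mid X,V]-\mathbb E[\mathsf K\mid X]-\zeta^Y\big[2\mathbb E(\nabla_1K(V,V')\mid Y=\cdot)\big](Y).
\end{aligned}$$
Then, for all $d_1,d_2$,
$$\sqrt n(\hat\eta_n-\mathbb E\hat\eta_n)\Rightarrow N\Big(0,\ D_K^{-2}\big(\operatorname{Var}\psi+\tfrac2k\,\mathbb E(\mathsf K^\circ)^2\big)\Big).$$

This answers the question of [DGS] for the stated class, though not for all their graphs and laws. The limit theorems here do not cover unbounded supports or the spherical uniform reference, whose density is unbounded.

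Below, $c,C$ denote positive constants independent of $n$, and sd is standard deviation.

## 2. The exact identities

Call a matrix *generic* if no cycle in the complete bipartite graph on its rows and columns has alternating sum zero. For any number of sample points, $(\langle X_i,h_j\rangle)$ is almost surely generic. The ranks are its maximum-weight matching.

The next lemma is the linkage property of Sturmfels and Zelevinsky [SZ]. Related trees in random assignment problems are studied in [CSS, M].

**Lemma 7.** Let $(c_{ij})$ be a generic $(m-1)\times m$ matrix. There is $\phi\in\mathbb R^m$ such that, in each row, $c_{ij}-\phi_j$ is maximized at exactly two columns. These pairs form a spanning tree on the columns. If column $r$ is deleted, the unique optimal matching sends each row to the endpoint of its edge farther from $r$. Its weight is $\mathrm{const}-\phi_r$.

*Proof.* Maximize total weight in the transportation problem with row masses $1$ and column masses $(m-1)/m$. Take an optimal dual solution, so $c_{ij}\le\alpha_i+\phi_j$. The pairs with equality form a forest, by genericity, and support an optimal plan.

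Each row has degree at least two, because column masses are below one. A forest on $2m-1$ vertices has at most $2m-2$ edges. So it is a tree, and each row has degree two. The stated matching uses only pairs with equality, hence is optimal, with weight $\sum\alpha_i+\sum\phi_j-\phi_r$. Genericity gives uniqueness. ∎

*Proof of Theorem 1(a).* Apply the lemma to $X_1,\dots,X_{n-1}$. An added point $x$ receives the grid point maximizing $\langle x,h_j\rangle-\phi_j$. Thus
$$L_j=\{x:\langle x,h_j\rangle-\phi_j=u_\phi(x)\},\qquad u_\phi(x)=\max_l(\langle x,h_l\rangle-\phi_l).\tag{1}$$

Now take $N=n-1+k$ i.i.d. points. Each subset $B$ of size $n-1$ determines weights $\phi^B$. Almost surely, the points of $B$ are exactly those with two maximizers. Let $\kappa^B_j$ count the other points in cell $j$. We show that $B\mapsto\kappa^B$ is injective, a fact from the combinatorics of matching fields [BZ, LS].

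Suppose $\kappa^B=\kappa^{B'}=\kappa$ and $\phi^{B'}-\phi^B$ is nonconstant. Let $J$ be the set where this difference is smallest. A point with some $\phi^B$-maximizer in $J$ has all its $\phi^{B'}$-maximizers in $J$. A spanning tree has at least $|J|$ edges meeting the proper subset $J$, and at most $|J|-1$ edges inside it. Hence
$$\sum_{j\in J}\kappa_j+|J|\le\sum_{j\in J}\kappa_j+|J|-1,$$
a contradiction. So the weights differ by a constant, and $B=B'$.

There are $\binom N{n-1}$ subsets and equally many nonnegative integer vectors with sum $k$. The map is therefore a bijection. By exchangeability, $\kappa^B$ is uniform for each fixed $B$. Given the points of $B$, it is multinomial. Consequently
$$\mathbb E\prod_jw_j^{\kappa_j}=\frac{(n-1)!\prod_j\kappa_j!}{(n-1+k)!}.$$
These are the moments of the uniform law on the simplex. ∎

*Proof of Theorem 1(b).* Condition on $X_3,\dots,X_n$. Let $a(x,y)$ be $f$ evaluated at $x$ and its rank in the sample $(x,y,X_3,\dots,X_n)$. Put $m(y)=\int a(x,y)\,d\mu(x)$, so $M_1=m(X_2)$ and $M_2=m(X_1)$.

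Draw $x,y,z$ independently from $\mu$. Apply Lemma 7 with the $n$ grid points as rows and the $n+1$ sample points as columns. If $z$ is deleted, the rank of $x$ is the first edge on the tree path from $x$ to $z$. Hence $a(x,y)\ne a(x,z)$ only if $x$ lies between $y$ and $z$ in the tree. In that case $y$ does not lie between $x$ and $z$. Therefore
$$\big(a(x,y)-a(x,z)\big)\big(a(y,x)-a(y,z)\big)=0 .$$
Taking expectations gives $\mathbb E[a(x,y)a(y,x)]-2\mathbb E[a(x,y)m(x)]=-\mathbb Em^2$. Adding $(\mathbb Em)^2$ to both sides gives
$$\mathbb E\big[(a(x,y)-m(y))(a(y,x)-m(x))\big]=-\operatorname{Var}m.\qquad∎$$

Since $T_n(f)=\sum\Delta_i+\sum M_i$, part (b) and Minkowski's inequality yield
$$\operatorname{sd}T_n(f)\le\big(n\,\mathbb Ef(X_1,\hat R_1)^2\big)^{1/2}+n\operatorname{sd}M_f,\qquad M_f=\int f(x,\nabla u_\phi(x))\,d\mu(x).\tag{2}$$
By part (a), $\nabla u_\phi$ is the Brenier map from $\mu$ to $\sum w_j\delta_{h_j}$, with $w$ uniform on the simplex. So $M_f$ is a function of $w$ alone, and we can now differentiate it.

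## 3. The variance inequality

Assume (A) and $|h_j|\le\rho$. Consider cells (1) with positive masses $w_j$. Let $F_{jk}=L_j\cap L_k\cap\Omega$, let $s_{jk}$ be its surface measure, and let $\ell_{jk}=|h_j-h_k|$. For $f$ continuous in $x$, define
$$\mathcal D_\phi(f)=\sum_{j<k}\int_{F_{jk}}\frac{(f(x,h_j)-f(x,h_k))^2}{\ell_{jk}}\,p\,d\mathcal H^{d-1}.$$
Write $\mathcal D_\phi(\cdot,\cdot)$ for the associated bilinear form. A vector $\gamma\in\mathbb R^n$ is identified with the score $f(x,h_j)=\gamma_j$, and with the function equal to $\gamma_j$ on $L_j$. Its variance under the weights $w$ is $\operatorname{Var}_w\gamma$.

**Lemma 8.** We have $\sum_{j<k}s_{jk}\ell_{jk}\le C\rho$ and $\operatorname{Var}_w\gamma\le C\rho\,\mathcal D_\phi(\gamma)$.

Discrete Poincaré inequalities of this kind appear in [MDC]. We give a direct proof.

*Proof.* Let $g_j\ge0$. The outer normal of $L_j$ on $F_{jk}$ is $(h_k-h_j)/\ell_{jk}$. Apply the divergence theorem to the constant field $g_jh_j$ on $L_j\cap\Omega$ and sum over $j$. Since
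$$g_jh_j-g_kh_k=\tfrac12(g_j+g_k)(h_j-h_k)+\tfrac12(g_j-g_k)(h_j+h_k),$$
we obtain
$$\tfrac12\sum_{j<k}s_{jk}\ell_{jk}(g_j+g_k)\le\rho\Big(\sum_{j<k}s_{jk}|g_j-g_k|+\int_{\partial\Omega}g\Big).\tag{3}$$
Taking $g=1$ proves the first claim.

Shift $\gamma$ to have Lebesgue median zero on $\Omega$, and let $I$ be the total variation of $\gamma|\gamma|$ in $\Omega$. The Poincaré and trace inequalities for BV functions give $\int_\Omega\gamma^2+\int_{\partial\Omega}\gamma^2\le CI$. For $g=\gamma^2$, the right side of (3) is thus at most $C\rho I$. By Cauchy–Schwarz,
$$I^2\le\Big(\sum_{j<k}s_{jk}|\gamma_j-\gamma_k|(|\gamma_j|+|\gamma_k|)\Big)^2\le C\,\mathcal D_\phi(\gamma)\,\rho I .$$
Hence $\operatorname{Var}_w\gamma\le CI\le C\rho\,\mathcal D_\phi(\gamma)$. ∎

*Proof of Theorem 2.* By mollifying in $x$, we may assume $f$ is continuous in $x$. We use the standard differentiation formula for the cells (1) [KMT]. As long as all masses are positive, $\int_{L_j\cap\Omega}\theta\,dx$ is $C^1$ in $\phi$, with $k$-th derivative $\ell_{jk}^{-1}\int_{F_{jk}}\theta$ for $k\neq j$. The formula extends from Hölder to continuous $\theta$ by uniform approximation.

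In a direction $\xi$ it gives
$$d_\phi\langle\gamma,w\rangle[\xi]=-\mathcal D_\phi(\gamma,\xi),\qquad d_\phi M_f[\xi]=-\mathcal D_\phi(f,\xi).$$
By Brenier's theorem, $\phi\mapsto w$ is a bijection, modulo constants, onto the open simplex. By Lemma 8 it is a $C^1$ diffeomorphism. So $\gamma=\nabla_wM_f$ satisfies $\mathcal D_\phi(\gamma,\xi)=\mathcal D_\phi(f,\xi)$ for all $\xi$. Taking $\xi=\gamma$ gives $\mathcal D_\phi(\gamma)\le\mathcal D_\phi(f)$.

The uniform law on the simplex satisfies the Wright–Fisher Poincaré inequality [St]:
$$\operatorname{Var}G(w)\le n^{-1}\,\mathbb E\operatorname{Var}_w(\nabla G(w)).$$
For bounded $G$ that is $C^1$ only in the interior, apply it to $G((1-\varepsilon)w+\varepsilon/n)$ and let $\varepsilon\to0$. Together with Lemma 8 and (2), it yields
$$\operatorname{Var}T_n(f)\le2n\,\mathbb Ef(X_1,\hat R_1)^2+C\rho n\,\mathbb E\mathcal D_\phi(f).\tag{4}$$
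Finally, $\mathcal D_\phi(f)\le C\rho L^2$ by Lemma 8. ∎

## 4. The limiting energy

Assume (A) and (B). We use the following regularity theory.

By Caffarelli [C], $R:\bar\Omega\to\bar\Lambda$ is a bi-Hölder homeomorphism, whose inverse is the gradient of the conjugate potential $u^*$. In particular, $u^*$ is strictly convex on $\bar\Lambda$. The extension
$$u(x)=\max_{h\in\bar\Lambda}(\langle x,h\rangle-u^*(h))$$
is therefore $C^1$ on $\mathbb R^d$. It satisfies $|\nabla u(E)|\asymp|E\cap\Omega|$ for Borel sets $E$.

By De Philippis and Figalli [DF], $D^2u=H\,dx$ in $\Omega$. Here $H$ is integrable and, by the Monge–Ampère equation, positive definite almost everywhere. The measure $D^2u$ does not charge $\partial\Omega$, because the derivative of a continuous BV map charges no set of finite $\mathcal H^{d-1}$ measure.

Let $\mathbb H$ be the Hilbert space of vector fields with norm $\|v\|^2=\int\langle v,Hv\rangle\,d\mu$.

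**Lemma 9.** Let $\phi$ be the random weights in (1). For $f\in\mathcal F$,
$$\mathbb E\mathcal D_\phi(f)\to\|\nabla_hf(\cdot,R(\cdot))\|^2,\qquad\mathbb E|\hat R_1-R(X_1)|^2\to0 .$$

*Proof.* By Theorem 1(a), $\sum w_j\delta_{h_j}\to\nu$ weakly in probability. By subsequences and bounded convergence, it suffices to treat deterministic weights with this convergence.

Normalize $u_\phi$ to agree with $u$ at a point of $\Omega$. Any locally uniform limit is convex, has subgradients in $\bar\Lambda$, and its gradient transports $\mu$ to $\nu$. It therefore equals $u$ on $\Omega$. Its conjugate equals $u^*$ on $\bar\Lambda$ and is infinite elsewhere, so it equals $u$ everywhere.

Since $u$ is $C^1$, the subdifferentials $\partial u_\phi$ converge to $R$ uniformly on $\bar\Omega$. This proves the second claim, because $\hat R_n\in\partial u_\phi(X_n)$.

Put $v=\nabla_hf(\cdot,R)$. Uniformly on the facets,
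$$f(x,h_j)-f(x,h_k)=\langle v(x),h_j-h_k\rangle+o(\ell_{jk}).$$
In $\Omega$ we have $D^2u_\phi=\sum_{j<k}\ell_{jk}^{-1}(h_j-h_k)^{\otimes2}\,\mathcal H^{d-1}|_{F_{jk}}$. Lemma 8 then gives $\mathcal D_\phi(f)=\int_\Omega p\,\langle v,D^2u_\phi\,v\rangle+o(1)$. The positive semidefinite measures $D^2u_\phi$ converge vaguely on $\mathbb R^d$ to $D^2u$, which does not charge $\partial\Omega$. The first claim follows. ∎

Applying Lemmas 8 and 9 to $\gamma_j=\chi(h_j)$ gives
$$\operatorname{Var}_\mu(\chi\circ R)\le C\|\nabla\chi\circ R\|^2,\qquad\chi\in C^1(\bar\Lambda).\tag{5}$$

Let $\mathbb B$ be the space of fields $b$ such that $pb$ is smooth, divergence-free and compactly supported in $\Omega$. The map $v\mapsto Hv$ is continuous from $\mathbb H$ to $L^1$. De Rham's theorem therefore gives
$$\mathbb B^\perp=\{v\in\mathbb H:\ Hv=\nabla\zeta\text{ for some }\zeta\in W^{1,1}(\Omega)\}.$$
If $\Pi$ is the orthogonal projection onto $\mathbb B^\perp$, then $\zeta[v]$ is the unique mean-zero function with $\nabla\zeta[v]=H\Pi v$.

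**Proposition 10.** The fields $\nabla\chi\circ R$, $\chi\in C^1(\bar\Lambda)$, form a dense subspace of $\mathbb B^\perp$.

This needs an argument because $H$ may degenerate or blow up. We use Caffarelli's geometry of sections. Put
$$D(x,y)=u(x)-u(y)-\langle R(y),x-y\rangle,\qquad\delta(x,y)=D(x,y)+D(y,x).$$

**Lemma 11.** On $\bar\Omega$ we have $c\delta\le D\le\delta$ and $\delta(x,y)\le C(\delta(x,z)+\delta(y,z))$.

*Proof. Step 1: centered sections.* For $z\in\bar\Omega$ and $\tau>0$, there is an affine $P$ with $P(z)=u(z)+\tau$ such that $\Sigma=\{u<P\}$ is bounded with barycenter $z$ [C]. The barycenter divides every chord through it in a ratio between $1/d$ and $d$. By convexity, $|u-P|\le(d+1)\tau$ on $\Sigma$.

Let $\Sigma'=(z+\Sigma)/2$. Convexity of $\Omega$ gives $|\Sigma\cap\Omega|\le2^d|\Sigma'\cap\Omega|$, so $|\nabla u(\Sigma)|\le C|\nabla u(\Sigma')|$. This inequality is affinely invariant. Normalize so that $z=0$ and $B_1\subset\Sigma\subset B_C$. Then $|\nabla(u-P)|\le C\tau$ on $\Sigma'$, whence $|\nabla u(\Sigma)|\le C\tau^d$. Alexandrov's estimate $|u-P|^d\le C\operatorname{dist}(\cdot,\partial\Sigma)\,|\nabla u(\Sigma)|$ gives
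$$|u-P|\big(q+\kappa(z-q)\big)\le C\kappa^{1/d}\tau\qquad(q\in\partial\Sigma,\ 0\le\kappa\le1).\tag{6}$$

*Step 2: comparability.* Let $\delta=\delta(x,y)>0$ and suppose $D(y,x)\le\varepsilon\delta$. We bound $\varepsilon>0$ from below. Put $x_s=y+s(x-y)$ and $G(s)=D(x_s,y)/\delta-s$ for $s\in\mathbb R$. Then $G$ is convex, with $G(0)=0$, $G'(0)=-1$, $G'(1)=0$ and $G(1)\ge-\varepsilon$. So
$$G\ge-\varepsilon,\qquad G(s)\ge-s,\qquad G\le0\text{ on }[0,1].$$

Use Step 1 with $z=x_{s_0}$, $s_0=1/(2d+1)$, and $\tau=2\varepsilon\delta$. On the line, $(u-P)/\delta=G-l$ with $l$ affine and $l(s_0)\in[\varepsilon,2\varepsilon]$. Let $(a,b)$ parametrize the chord of $\Sigma$. Since $l(b)=G(b)\ge-\varepsilon$, the chord ratio gives
$$-a\le G(a)=l(a)\le(3d+2)\varepsilon .$$
If $(3d+2)\varepsilon\le s_0$, then $b\le s_0+2ds_0=1$, so $l(b)\le0$. Thus $l$ decreases, and $(u-P)(y)=-\delta l(0)\le-\tau/2$. In particular $a<0$. Now (6), with $q=x_a$ and $\kappa=|a|/(s_0-a)\le C\varepsilon$, forces $\varepsilon\ge c$.

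*Step 3: the triangle inequality.* Let $g(s)=D(x_s,y)$ on $[0,1]$. Since $sg'(s)=\delta(x_s,y)$, Step 2 gives $g(s)\le(1-c)sg'(s)$. Hence $g(1/2)\le2^{-1/(1-c)}g(1)$, and
$$D(x,z)+D(y,z)\ge u(x)+u(y)-2u(x_{1/2})=g(1)-2g(1/2)\ge c'\delta(x,y).\qquad∎$$

*Proof of Proposition 10.* The chain rule $\nabla(\chi\circ R)=H\,\nabla\chi\circ R$ gives the inclusion. For density, let $Hv=\nabla\zeta$ and put $e=\langle v,Hv\rangle$.

The sections $S(y,t)=\{x\in\bar\Omega:D(x,y)<t\}$ are convex. Convexity also gives $|S(y,At)|\le A^d|S(y,t)|$ for $A\ge1$. For each $y$ and almost every $x$,
$$\int_0^1\langle x-y,H(x_s)(x-y)\rangle\,ds\le\delta(x,y).\tag{7}$$
On $S=S(y,t)$, any two points have $\delta\le Ct$. Writing $\zeta_S$ for the Lebesgue average, we deduce
$$\int_S\langle x-y,H(x)(x-y)\rangle\,dx\le Ct|S|,\qquad\operatorname{avg}_S|\zeta-\zeta_S|\le C\big(t\operatorname{avg}_Se\big)^{1/2}.\tag{8}$$
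The first bound follows from (7) in polar coordinates around $y$. For the second, integrate $\nabla\zeta=Hv$ along the segment between two independent uniform points of $S$. Then use Cauchy–Schwarz, (7), and the fact that every convex combination of the two points has density at most $2^d/|S|$.

Choose a maximal family $\{y_k\}$ with $\delta(y_k,y_l)\ge t$ for $k\ne l$. It is finite by compactness. By Lemma 11 and volume doubling, for each fixed $A$ the sets $S(y_k,At)$ have overlap bounded uniformly in $t$, and intersecting ones have comparable volumes.

Fix a smooth $\theta\ge0$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\eta_k(h)=\theta\big((u(y_k)+u^*(h)-\langle y_k,h\rangle)/t\big).$$
For $h=R(x)$, the argument of $\theta$ is $D(y_k,x)/t$, and its gradient in $h$ is $(x-y_k)/t$. So $\eta_k\in C^1(\bar\Lambda)$, $\sum\eta_k\ge1$, and $\eta_k\circ R$ is supported in $S_k=S(y_k,Ct)$. By (8), $\|\nabla\eta_k\circ R\|^2\le C|S_k|/t$.

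Define $\chi_t=\sum_k\zeta_{S_k}\eta_k/\sum_k\eta_k$. Let $S_k^*=S(y_k,C't)$ contain every $S_l$ that meets $S_k$. By (8),
$$|\chi_t\circ R-\zeta_{S_k}|^2\le Ct\operatorname{avg}_{S_k^*}e\quad\text{on }S_k .$$
Since $\nabla\chi_t=\sum_k(\zeta_{S_k}-\chi_t)\nabla\eta_k/\sum_k\eta_k$, bounded overlap and (8) give
$$\|\nabla\chi_t\circ R\|\le C\|v\|,\qquad\|\chi_t\circ R-\zeta\|_{L^1}\le C\sqrt t\,\|v\| .$$
Any weak limit $v'$ of $\nabla\chi_t\circ R$ as $t\to0$ satisfies $Hv'=\nabla\zeta$, so $v'=v$. The weak and strong closures of a subspace coincide. ∎

If $\nabla\chi_m\circ R\to\Pi v$, then by (5) the centered functions $\chi_m\circ R$ converge in $L^2(\mu)$. Their gradients converge to $H\Pi v$ in $L^1$, so the limit is $\zeta[v]$. In particular, $\|\zeta[v]\|_{L^2(\mu)}\le C\|v\|$.

## 5. Proof of the main theorem

As in Hájek's one-dimensional argument, we combine a variance inequality with approximation of the score.

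*Proof of Theorem 3.* Put $f_0=f-\bar f$. Given $X_1,\dots,X_n$, the variables $f_0(Z_i,\hat R_i)-f_0(Z_i,R(X_i))$ are independent and centered. Their sum has variance $o(n)$ by Lemma 9. So we may assume $f=\bar f$.

For $\chi\in C^1(\bar\Lambda)$ and $b\in\mathbb B$, define $g\in\mathcal F$ by
$$f(x,h)=\big[f(x,R(x))-\chi(R(x))\big]+\chi(h)+\langle b(x),h-R(x)\rangle+g(x,h).$$
Sum the four terms over $(X_i,\hat R_i)$.

1. The first gives a sum of i.i.d. variables.
2. The second gives the constant $\sum_j\chi(h_j)$.
3. For the third, the functional in (2) is $\int\langle pb,\nabla(u_\phi-u)\rangle\,dx=0$. Its sum has variance $o(n)$, by (2) and Lemma 9.
4. The fourth satisfies $g(x,R(x))=0$ and $\nabla_hg(\cdot,R)=v-\nabla\chi\circ R-b$. It is controlled by (4) and Lemma 9.

Therefore
$$\limsup_n n^{-1/2}\operatorname{sd}\Big(T_n(f)-\sum_i\psi(X_i)\Big)\le C\|v-\nabla\chi\circ R-b\|+\operatorname{sd}_\mu(\chi\circ R-\zeta[v]).$$
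Let $\nabla\chi\circ R\to\Pi v$, using Proposition 10, and let $b\to v-\Pi v$. The right side tends to zero. ∎

*Proof of Corollary 4.* Denote the second sample by $(h_j)$, and put $G=T_n(f)-\sum\psi(X_i)-\sum\psi'(h_j)$. Independence of the samples gives
$$\operatorname{Var}G\le\mathbb E\operatorname{Var}(G\mid h)+\mathbb E\operatorname{Var}(G\mid X).$$
Each conditional variance is almost surely $o(n)$ by Theorem 3, and at most $Cn$ by Theorem 2. So $\operatorname{Var}G=o(n)$. ∎

**Population centering.** Suppose also that $R$ is bi-Lipschitz, that $D_h^2\bar f$ is bounded, and that $\zeta[v]=\chi\circ R$ with $\chi\in C^2(\bar\Lambda)$. Then $\mathbb H=L^2$, and we may take $b=v-\Pi v$ above. The third term has mean zero, and $|g|\le C|h-R(x)|^2$. The ranks minimize $\sum\Gamma(X_i,\hat R_i)$, where
$$\Gamma(x,h)=u(x)+u^*(h)-\langle x,h\rangle,$$
and here $\Gamma\asymp|h-R(x)|^2$. With $\mu_n$ the empirical measure, it follows that
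$$\mathbb Ef(Z_1,\hat R_1)-\mathbb Ef(Z_1,R(X_1))=\int\chi\,d(\nu_n-\nu)+O\big(\mathbb E\mathcal W_2^2(\mu_n,\mu)+\mathcal W_2^2(\nu_n,\nu)\big).$$
For $d\le3$ this is $o(n^{-1/2})$ whenever the two grid errors are.

## 6. Applications

Under (C), for some $c>0$,
$$\mathbb E|\hat R_1-R(X_1)|^2=O(n^{-c}).\tag{9}$$
Indeed, $\Gamma$ is Lipschitz and vanishes on the graph of $R$. So optimality gives $\mathbb E\Gamma(X_1,\hat R_1)\le C(\mathbb E\mathcal W_1(\mu_n,\mu)+\mathcal W_1(\nu_n,\nu))$, which decays polynomially. Suppose $\operatorname{dist}(x,\partial\Omega)>\varepsilon$. Nonnegativity of $\Gamma(\cdot,h)$ on the $\varepsilon$-ball around $x$ gives $|h-R(x)|\le\Gamma(x,h)/\varepsilon+C\varepsilon^\alpha$, where $\alpha$ is the Hölder exponent of $R$. The boundary layer has mass $O(\varepsilon)$. Taking $\varepsilon$ to be a small negative power of $n$ proves (9).

*Proof of Theorem 5(a).* First let the sample labels $\xi_i$ be i.i.d. Bernoulli$(\lambda)$, so the $X_i$ are i.i.d. from $\mu$. Put $\alpha_i=J(\hat R_i)-J(R(X_i))$. Then
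$$\sum\xi_iJ(\hat R_i)=\sum\xi_iJ(R(X_i))+\sum\pi(X_i)\alpha_i+\sum(\xi_i-\pi(X_i))\alpha_i .$$
By Theorem 3, the middle sum is a constant minus $\sum\zeta(X_i)$, up to $o_P(\sqrt n)$.

Now condition on $\sum\xi_i=n_1$, an event of probability at least $c/\sqrt n$. Since $\pi$ is bounded away from $0$ and $1$, this event has probability at most $C/\sqrt n$ given the $X_i$. So conditioning multiplies probabilities of events determined by the $X_i$ by at most a constant. The expansion of the middle sum persists. By (9), for some $c'>0$ we also still have $\sum\alpha_i^2\le n^{1-c'}$ with probability tending to one.

On that event, Hoeffding's inequality bounds the unconditioned probability that the last sum exceeds $\varepsilon\sqrt n$ in absolute value by $2e^{-2\varepsilon^2n^{c'}}=o(n^{-1/2})$. It is thus negligible after conditioning too. The classical central limit theorem finishes the proof. ∎

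From now on assume (D). Let $r$ be the density of $(X,Y)$ with respect to $\mu_X\otimes\mu_Y$. It is smooth and bounded. The next lemma separates the two sets of ranks.

**Lemma 12.** Let $g_{ij}=g(X_i,Y_j)$, where $|g|\le1$ and the random function $g$ depends only on the two unordered sets $\{X_i\}$ and $\{Y_j\}$. Put $r_{ij}=r(X_i,Y_j)$ and $s^2=n^{-2}\,\mathbb E\sum_{i,j}g_{ij}^2$. Then
$$\mathbb E\Big|\sum_ig_{ii}-\frac1n\sum_{i,j}r_{ij}g_{ij}\Big|\le C(1+s\sqrt n)\log n .$$

*Proof.* Bars denote averages of matrix entries. If $A$ has entries in $[0,L]$, then
$$\operatorname{per}(A)/n!\le n^{C(L)}e^{n(\bar A-1)}.\tag{10}$$
To see this, write $\operatorname{per}A=L^n\,\mathbb E\operatorname{per}A'$, where $A'$ has independent Bernoulli$(A_{ij}/L)$ entries. Bregman's theorem [B] bounds $\operatorname{per}A'$ by $\prod_i(m_i!)^{1/m_i}$, where the $m_i$ are its row sums. By Stirling's formula each factor is at most $(m_i+C\log n)/e$. Take expectations, and use $x\le e^{x-1}$ and $n!\ge(n/e)^n$.

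Let $A_{ij}=r_{ij}e^{\theta g_{ij}}$ with $|\theta|\le1$. Change measure to the law $Q$ under which the two samples are independent, and average over permutations of the $Y_j$. By (10),
$$\mathbb E\,e^{\theta\sum g_{ii}-n(\bar A-1)}=\mathbb E_Q\big[e^{-n(\bar A-1)}\operatorname{per}(A)/n!\big]\le n^C .$$
Let $\Xi$ be the difference in the statement. Use $e^x\le1+x+x^2$ for $|x|\le1$, add the bounds for $\pm\theta$, and apply Jensen's inequality. For $0<\theta\le1$ this gives
$$\theta\,\mathbb E|\Xi|\le C\log n+C\theta^2ns^2+n\,\mathbb E(\bar r-1).$$
The last term equals $\mathbb Er(X_1,Y_1)-1\le C$. Choose $\theta=1/(1+s\sqrt n)$. ∎

For $a,b\in C^1$, put $\alpha_i=a(\hat U_i)-a(U_i)$ and
$$\beta_i=b(\hat V_i)-b(V_i),\qquad B(x)=\frac1n\sum_lr(x,Y_l)\beta_l,\qquad\bar B=\mathbb EB,\qquad\tilde B=B-\bar B.$$
Then
$$\|\bar B\|_{C^1}\to0,\qquad\mathbb E\|\tilde B\|_{C^1}^2\le C/n.\tag{11}$$
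The first claim follows from (9). For the second, apply Theorem 2 to the $x$-derivatives of $B(x)$, integrate over $x$, and use Sobolev embedding.

Write $\Xi_n\approx\Xi_n'$ if their difference, minus its mean, is $o(\sqrt n)$ in $L^1$.

*Proof of Theorem 5(b).* We have
$$a(\hat U_i)b(\hat V_i)=a(U_i)b(V_i)+\alpha_ib(V_i)+a(U_i)\beta_i+\alpha_i\beta_i.$$
Theorem 3 shows that the two middle terms contribute $-\sum\zeta_1(X_i)$ and $-\sum\zeta_2(Y_i)$. For the last term,
$$\sum\alpha_i\beta_i\approx\sum\alpha_iB(X_i)\approx\sum\alpha_i\bar B(X_i)\approx0 .$$
The first step uses Lemma 12 and (9). The second uses (9) and (11). The third uses Theorem 2 and $\|\bar B\|_\infty\to0$. ∎

*Proof of Theorem 6.* Both $F_n$ and the denominator of $\hat\eta_n$ are deterministic, and the denominator tends to $D_K$. So we study $N=\sum W_{ij}K(\hat V_i,\hat V_j)$.

The rows of $W$ sum to one. Its column sums are bounded, and all but $o(n)$ equal one. By Lemma 9 and continuity of $(R^X)^{-1}$,
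$$\mathbb E\sum W_{ij}|X_i-X_j|=o(n).\tag{12}$$
First replace $K(s,t)$ by a product $a(s)b(t)$ of $C^1$ functions. Define $A,\bar A,\tilde A$ from $a$ just as $B,\bar B,\tilde B$ were defined from $b$.

*Step 1: removing the empirical $Y$-ranks.* Let $\gamma_i=\gamma(X_i,Y_i)$, where $\gamma$ is a bounded random function depending only on the two unordered samples. We claim
$$\mathbb E\Big|\sum W_{ij}\gamma_i\big(\beta_j-B(X_j)\big)\Big|=o(\sqrt n).\tag{13}$$
Let $I$ be an independent uniform subset of size $m=\lfloor n/2\rfloor$. Since $W_{ii}=0$, the sum is a bounded multiple of the average over $I$ of
$$\sum_{j\in I}c_j(\beta_j-B(X_j)),\qquad c_j=\sum_{i\notin I}W_{ij}\gamma_i.$$
Condition on $I$ and the observations outside it. Then $c_j$ is a bounded function of $X_j$ and the two unordered subsamples indexed by $I$. Lemma 12 and (9) allow us to replace $\beta_j$ by $B_I(X_j)$, where $B_I(x)=m^{-1}\sum_{l\in I}r(x,Y_l)\beta_l$. Given all the data, sampling without replacement gives
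$$\mathbb E_I|B_I(X_j)-B(X_j)|^2\le Cn^{-2}\sum_l\beta_l^2.$$
With (9), this proves (13).

The same proof applies to the transpose of $W$. Using both versions,
$$N\approx\sum W_{ij}\big(a(V_i)+A(X_i)\big)\big(b(V_j)+B(X_j)\big).$$

*Step 2: the terms containing $\tilde A$ or $\tilde B$.* Let $g_a(x)=\mathbb E[a(V)\mid X=x]$, and define $g_b$ likewise. By (11), the terms $\tilde A\tilde B$, $\bar A\tilde B$ and $\tilde A\bar B$ are negligible.

The measures $n^{-1}\sum W_{ij}a(V_i)\delta_{X_j}$ have bounded total variation. By (12), the law of large numbers and Arzelà–Ascoli, they converge to $g_a\mu_X$ in mean square in the dual of $C^1$. So (11) and Theorem 3 give
$$\sum W_{ij}a(V_i)\tilde B(X_j)\approx n\int g_aB\,d\mu_X=\sum_l\kappa_a(Y_l)\beta_l\approx-\sum_l\zeta^Y[\kappa_a\nabla b\circ R^Y](Y_l),$$
where $\kappa_a(y)=\mathbb E[a(V')\mid Y=y]$. The term containing $\tilde A$ is symmetric.

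*Step 3: the remaining terms.* Put $\epsilon_i=a(V_i)-g_a(X_i)$, $\epsilon_i'=b(V_i)-g_b(X_i)$, $G_a=g_a+\bar A$ and $G_b=g_b+\bar B$. What remains is
$$\sum W_{ij}(\epsilon_i+G_a(X_i))(\epsilon_j'+G_b(X_j)).$$
Computing variances given the $X_i$, and using (11) and (12), replaces its two cross terms by $\sum\epsilon_ig_b(X_i)+\sum\epsilon_i'g_a(X_i)$.

Next, let $X_{(j)}$ be the observation of rank $h_j$. The vector $(X_{(j)})$ has density $n!\prod p_X(x_j)$ on the set
$$\Big\{x\in\Omega_X^n:\ \sum_j\langle x_j,h_j-h_{\sigma(j)}\rangle\ge0\text{ for all permutations }\sigma\Big\}.$$
This set is convex, so the law is uniformly log-concave. The Brascamp–Lieb inequality [BL] gives $\operatorname{Var}\Psi\le C\,\mathbb E|\nabla\Psi|^2$ for $C^1$ functions $\Psi$ of this vector. Take
$$\Psi=\sum W_{ij}G_a(X_i)G_b(X_j)-\sum g_a(X_i)g_b(X_i).$$
In rank order the weights are deterministic. By (11), (12) and the row and column sums of $W$, we have $\mathbb E|\nabla\Psi|^2=o(n)$. So $\Psi\approx0$. This is the only use of log-concavity.

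*Step 4: conclusion.* A Fourier expansion writes the smooth kernel as $K=\sum_la_l\otimes b_l$, with $\sum_l\|a_l\|_{C^1}\|b_l\|_{C^1}<\infty$. Every centered error above is at most $C\sqrt n\,\|a\|_{C^1}\|b\|_{C^1}$ in $L^1$. Dominated convergence therefore gives
$$N\approx\sum_{i,j}W_{ij}K^\circ_{ij}+\sum_i\psi(X_i,Y_i),$$
where $K_{ij}^\circ$ is $K(V_i,V_j)$ centered in each argument given $(X_i,X_j)$.

Given the $X_i$, the terms of distinct edges are uncorrelated with each other and with the vertex terms. By (12), their total conditional variance, divided by $n$, tends to $\frac2k\mathbb E(\mathsf K^\circ)^2$. The edge terms and the variables $\psi(X_i,Y_i)-\mathbb E[\psi\mid X_i]$ have a conditional dependency graph of bounded degree. After truncating $\psi$ in $L^2$, the central limit theorem for such graphs [BR] gives a conditional Gaussian limit with variance
$$\tfrac2k\,\mathbb E(\mathsf K^\circ)^2+\mathbb E\operatorname{Var}(\psi\mid X).$$
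The remaining sum $\sum\mathbb E[\psi\mid X_i]$ contributes an independent Gaussian limit with variance $\operatorname{Var}\mathbb E[\psi\mid X]$. Adding the variances proves the theorem. ∎
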